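\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\bbQ}{\mathbb{Q}} \newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}} \newcommand{\bbD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cB}{\mathcal{B}} \newcommand{\cM}{\mathcal{M}}
\newcommand{\Tr}{\mathrm{Tr}} \newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{Hom}} \newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\T}{\mathsf{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Primitive schemes with non-cyclotomic eigenvalues]{Primitive association schemes with non-cyclotomic eigenvalues}
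\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every digraph in a commutative association scheme is diagonalizable, and if the scheme comes from a permutation group then its eigenvalues lie in a cyclotomic field. In 1980, S.~Norton asked whether the latter conclusion holds without the group. We show that it fails even for primitive schemes, and with the least possible number of classes: there are infinitely many primitive symmetric schemes with four classes whose splitting field has Galois group $\Sym(3)$. We also determine the splitting fields of primitive commutative schemes, and the algebras that occur as direct factors of adjacency algebras of primitive schemes. Both results follow from an existence theorem for schemes with a prescribed adjacency algebra.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

All digraphs are finite, and the eigenvalues of a digraph are those of its adjacency matrix. Write $I$ for the identity matrix and $J$ for the all-ones matrix. An \emph{association scheme} with $d$ \emph{classes} is a partition of a complete digraph into $d$ digraphs whose adjacency matrices $A_1,\dots,A_d$ are permuted by transposition and, together with $I$, span an algebra over $\bbQ$. This is the \emph{adjacency algebra}. The scheme is \emph{commutative} if this algebra is commutative, \emph{symmetric} if every $A_a$ is symmetric, and \emph{primitive} if every class is connected. The eigenvalues of the classes of a commutative scheme generate a Galois extension of $\bbQ$, called its \emph{splitting field}. The orbital digraphs of a transitive permutation group form a scheme, which is primitive exactly when the group is primitive.

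Symmetry alone says little about the spectrum of a digraph. Building on work of Godsil~\cite{Godsil}, Babai~\cite{Babai} showed that the minimal polynomial of any integral matrix divides that of some arc-transitive digraph, and he raised the corresponding problem of diagonalizability in the primitive case. Li, Xia, Zhou and Zhu~\cite{LXZZ} solved it by constructing non-diagonalizable vertex-primitive digraphs, and Razafimahatratra~\cite{Raz} recently found examples that are also arc-transitive.

Commutativity changes the picture. The classes of a commutative scheme have normal adjacency matrices, so they are diagonalizable. If the scheme comes from a group, then character theory shows that its splitting field lies in a cyclotomic field. Norton asked in 1980 whether this is so for every commutative scheme; see~\cite[p.~123]{BI} and~\cite{MT}. Munemasa~\cite{Munemasa} proved it for schemes with rational Krein parameters. Herman and Maleki~\cite{HM} proved it for schemes with at most three classes and for non-symmetric schemes with four classes. They also found feasible parameter sets for symmetric counterexamples with four classes, but no scheme realizing one. As with Babai's problem, it is natural to ask for primitive examples, which cannot be built up from a quotient and its fibres.

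\begin{problem}\label{pro}
Which fields are splitting fields of primitive commutative association schemes? Can such a scheme with four classes have non-cyclotomic eigenvalues?
\end{problem}

We solve Problem~\ref{pro} by prescribing the adjacency algebra. An \emph{algebra} is a finite-dimensional associative $\bbQ$-algebra with identity, and $\Tr$ denotes the trace of its left regular representation. An involution $*$ of an algebra is \emph{positive} if $\Tr(\alpha^*\alpha)>0$ for all $\alpha\neq0$. A \emph{representation} of degree $k$ of an algebra with involution is a unital homomorphism $M$ into $M_k(\bbQ)$ with $M(\alpha^*)=M(\alpha)^\T$. Put $\bbD=\bbZ[1/2]$.

\begin{definition}\label{DEFadm}
Let $\cA$ be an algebra with a positive involution and with simple factors $\cA_1=\bbQ,\cA_2,\dots,\cA_s$. Let $\tau=\sum_iw_i\Tr_{\cA_i}$, where the $w_i$ are positive elements of $\bbD$ and $\tau(1)=1$. A basis $b_1,\dots,b_d$ of $\cA$ with $d\geq2$ is \emph{admissible} for $\tau$ if the following hold:
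\begin{enumerate}[\rm(a)]
\item $b_1$ is the identity of $\cA_1$, $b_1+\dots+b_d=1$, and $*$ permutes the basis;
\item $\tau(b_a^*b_c)=0$ for $a\neq c$;
\item $\bbD b_1+\dots+\bbD b_d$ is closed under multiplication.
\end{enumerate}
We write $\pi_a=\tau(b_a)$.
\end{definition}

\begin{construction}\label{CONcubic}
Let $K=\bbQ(\theta)$, where $\theta^3=6\theta+3$, and let $\cA=\bbQ\times K$ with the trivial involution and $\tau=\frac14\Tr$. Let $b_1$ be the identity of the factor $\bbQ$, and in the factor $K$ let
\[
b_2=\frac{3\theta^2+2\theta-10}{64},\qquad b_3=\frac{\theta^2-2\theta-2}{8},\qquad b_4=\frac{-11\theta^2+14\theta+90}{64}.
\]
\end{construction}

\begin{remark}
Lemma~\ref{LEMcubic} shows that this basis is admissible, with $(\pi_1,\dots,\pi_4)=(\frac14,\frac3{128},\frac3{16},\frac{69}{128})$.
\end{remark}

Our main results are the following two theorems.

\begin{theorem}\label{THEexist}
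Let $b_1,\dots,b_d$ be an admissible basis of $\cA$. For infinitely many powers $N$ of $2$, there is a representation $B$ of $\cA$ of degree $N^2$ such that
\begin{equation}\label{Eqclasses}
A_a=N\,B(b_a)+\pi_aJ-(N\pi_a+\delta_{a1})I\qquad(1\leq a\leq d)
\end{equation}
are the adjacency matrices of a primitive association scheme. Its adjacency algebra is isomorphic to $\bbQ\times\cA$, and it is symmetric if $*$ is trivial.
\end{theorem}

\begin{theorem}\label{THEmain}
The following hold:
\begin{enumerate}[\rm(a)]
\item there are infinitely many primitive symmetric schemes with four classes whose splitting field is that of $x^3-6x-3$, and so lies in no cyclotomic field;
\item an algebra is a direct factor of the adjacency algebra of a primitive scheme if and only if it has a positive involution;
\item a Galois number field is the splitting field of a primitive commutative scheme if and only if it is totally real or a CM field, and of a primitive symmetric scheme if and only if it is totally real.
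\end{enumerate}
\end{theorem}

By~\cite{HM}, the number four in part~(a) cannot be reduced.

To prove Theorem~\ref{THEexist}, we regard the matrix entries of a representation as linear functionals on $\cA$ and force the off-diagonal entries to take just $d$ values. The assembly of a large matrix from small ones through affine geometries follows the constructions of strongly regular graphs by Wallis~\cite{Wallis} and Fon-Der-Flaass~\cite{FDF}. The orthogonal matrices in Lemma~\ref{LEMsign} are of the kind used for Kerdock codes~\cite{CCKS}.

The paper is organized as follows. Section~\ref{sec2} collects the results we quote and produces a first integral representation. Section~\ref{sec3} shows that the entries of a representation can be prescribed up to sign and scale, subject only to a lattice condition and a second moment condition. In Section~\ref{sec4} we remove the signs, and in Section~\ref{sec5} we eliminate the zero entries and prove Theorem~\ref{THEexist}. Theorem~\ref{THEmain} is deduced in Section~\ref{sec6}, and Section~\ref{sec7} contains some questions.

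\section{Preliminaries}\label{sec2}

We use three results from design theory.

\begin{lemma}[{Wilson~\cite{Wilson72}}]\label{LEMcyc}
Fix positive integers $e$ and $k$. Let $F$ be a sufficiently large finite field whose multiplicative group has a subgroup $T$ of index $e$. For any cosets $C_{xy}$ of $T$, where $1\leq x<y\leq k$, there are $a_1,\dots,a_k\in F$ with $a_y-a_x\in C_{xy}$ for all $x<y$.
\end{lemma}

The next lemma is the existence theorem for pairwise balanced designs with block sizes $q$ and $2q$. Its divisibility conditions hold because $\gcd(q-1,2q-1)=1$ and $\gcd(q(q-1),2q(2q-1))=q$.

\begin{lemma}[{Wilson~\cite{Wilson75}}]\label{LEMpbd}
Let $q\geq2$ be a power of $2$. For every sufficiently large $m\equiv1\pmod q$, an $m$-set has a family of subsets of sizes $q$ and $2q$ such that any two distinct points lie in exactly one of them.
\end{lemma}

The third result is the regular case of the decomposition theorem for graphs of large minimum degree.

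\begin{lemma}[{Barber, K\"uhn, Lo and Osthus~\cite{BKLO}}]\label{LEMdec}
Let $H$ be a regular graph of order $k$ and valency $D\geq1$. There is $\varepsilon>0$ such that the following holds for all sufficiently large multiples $n$ of $k$. If a regular graph of order $n$ has valency divisible by $D$ and at least $(1-\varepsilon)n$, then its edge set can be partitioned into copies of $H$.
\end{lemma}

We also need a standard fact on quadratic forms.

\begin{lemma}\label{LEMuni}
Any two unimodular $\bbD$-lattices on a positive definite rational quadratic space of dimension at least $5$ are isometric.
\end{lemma}

\begin{proof}
The lattices are isometric at every odd prime, so they lie in the same genus over $\bbD$. Their local spinor norms contain all units, so this genus is a single spinor genus. The space is isotropic over $\bbQ_2$, so by strong approximation the spinor genus is a single class. See~\cite[\S92, \S102 and Theorem~104:5]{OMeara}.
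\end{proof}

An algebra with a positive involution is semisimple, the involution preserves each simple factor, and $\Tr(\alpha^*)=\Tr(\alpha)$. A number field has a positive involution exactly when it is totally real or a CM field; see~\cite[\S21]{Mumford}. For a representation $M$, we regard the entry $M_{xy}$ as the linear functional $\alpha\mapsto M(\alpha)_{xy}$. For a functional $u$ put $u^*(\alpha)=u(\alpha^*)$, so that $M_{yx}=M_{xy}^*$.

\begin{lemma}\label{LEMint}
Let $\cB$ be an algebra with involution and $R$ a $*$-invariant $\bbD$-order in $\cB$. Let $V$ be a $\cB$-module of dimension $n\geq2$ with a submodule isomorphic to $\cB$, and with a positive definite symmetric bilinear form for which $\alpha^*$ is adjoint to $\alpha$. Then $\cB$ has a representation of degree $4n$, equivalent to four copies of $V$, whose entries span $\Hom_\bbD(R,\bbD)$ over $\bbD$.
\end{lemma}

\begin{proof}
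Write $V=\cB\perp V'$ and choose an $R$-invariant $\bbD$-lattice $\Lambda=R\perp\Lambda'$ on $V$. After scaling the form, $\Lambda$ is contained in its dual $\Lambda^\#$, which is also $R$-invariant. Choose an odd integer $e$ with $e\Lambda^\#\subseteq\Lambda$, and integers $s,t$ with $1+s^2+t^2\equiv0\pmod e$. Let $T=\left(\begin{smallmatrix}s&t\\-t&s\end{smallmatrix}\right)$ act on $V^2$, and put
\[
\Lambda_1=\{(y,z)\in(\Lambda^\#)^2\times(\Lambda^\#)^2\mid z-Ty\in\Lambda^2\}.
\]
This lattice is $R$-invariant. The inner product of $(y,z)$ and $(y',z')$ is congruent modulo $\bbD$ to $(1+s^2+t^2)\langle y,y'\rangle$, so $\Lambda_1$ is integral. It contains $\Lambda^4$ with index $|\Lambda^\#/\Lambda|^2$, so it is unimodular. By the four square theorem, $V^4$ is isometric to the standard space $\bbQ^{4n}$. Hence $\Lambda_1$ has an orthonormal basis by Lemma~\ref{LEMuni}. Let $M$ be the representation in this basis.

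If $M(\alpha)$ has all entries in $\bbD$, then $\alpha$ preserves $\Lambda_1$, and hence its first projection $\Lambda^\#$. Then $\alpha^*$ preserves $\Lambda$, and applying it to $1\in R$ gives $\alpha\in R$. Thus $R$ is exactly the set of elements on which all $M_{xy}$ take values in $\bbD$. The lemma follows by duality.
\end{proof}

From now until the end of Section~\ref{sec5}, fix an admissible basis $b_1,\dots,b_d$ of $\cA$ for $\tau$. Its $\bbD$-span $O$ is an order, so $\tau(O)\subseteq\bbD$. Since $\pi_a=\tau(b_a^*\cdot1)=\tau(b_a^*b_a)$, the $\pi_a$ are positive elements of $\bbD$ with sum $1$. Let $f_1,\dots,f_d$ be the dual basis. Then $f_a(1)=1$, $\tau=\sum_a\pi_af_a$, and $\psi=f_1$ is the projection of $\cA$ onto $\cA_1=\bbQ$. Put
\[
\ell_a=f_a-\tau,\qquad L=\bbD\ell_1+\dots+\bbD\ell_d,\qquad C(\alpha,\beta)=\tau(\alpha\beta^*)-\tau(\alpha)\tau(\beta).
\]
The $\ell_a$ are distinct and nonzero, and $*$ permutes them, preserving the weights $\pi_a$. Orthogonality of the basis gives
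\begin{equation}\label{Eqmoments}
\sum_a\pi_a\ell_a=0\ \text{ and }\ \sum_a\pi_a\,\ell_a\otimes\ell_a=C\neq0.
\end{equation}
If a representation $M$ of $\cA$ has all diagonal entries equal to $\tau$, then the $(x,x)$-entry of $M(\alpha\beta^*)=M(\alpha)M(\beta)^\T$ gives
\begin{equation}\label{Eqrow}
\sum_{y\neq x}M_{xy}\otimes M_{xy}=C\quad\text{for every }x.
\end{equation}

\begin{lemma}\label{LEMseed}
The algebra $\cA$ has a representation of degree a power of $2$ whose diagonal entries equal $\tau$ and whose off-diagonal entries span $L$ over $\bbD$.
\end{lemma}

\begin{proof}
Take a large power $n$ of $2$ and apply Lemma~\ref{LEMint} to $O$ and the module $\bigoplus_i\cA_i^{nw_i}$ of dimension $n$, with the form $\Tr(\alpha^*\beta)$. We obtain a representation $M'$ of degree $k=4n$ with $\tr M'=k\tau$. The map $f\mapsto f-f(1)\tau$ takes $\Hom_\bbD(O,\bbD)$ onto $L$, so the entries of $M'-\tau I$ span $L$.

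Let $\mathcal P$ consist of the $k\times k$ Kronecker products of the matrices
$\left(\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
This is a $\bbD$-basis of $M_k(\bbD)$, orthonormal for $k^{-1}\tr(P^\T P')$, and closed up to sign under products and transposition. Let $\cA$ act on $M_k(\bbQ)$ by left multiplication through $M'$. In the basis $\mathcal P$, the $(P,P')$-entry is $k^{-1}\tr(P'P^\T M')$. This equals $\tau$ for $P=P'$. The other entries are, up to sign, the coordinates of $M'-\tau I$ at the non-identity elements of $\mathcal P$, so they span $L$.
\end{proof}

\section{Representations with prescribed entries}\label{sec3}

Let $\Omega$ be a finite set. A \emph{model} is a family $(M^\omega)_{\omega\in\Omega}$ of representations of $\cA$ that have a common degree $k$, which is a power of $2$, and have all diagonal entries equal to $\tau$. Its \emph{entry vectors} are the tuples $u_{xy}=(M^\omega_{xy})_{\omega\in\Omega}$ with $x\neq y$. Its \emph{second moment} is $k^{-1}\sum_{x\neq y}u_{xy}\otimes u_{xy}$.

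Fix a model, and let $W$ be the $\bbD$-module spanned by its entry vectors. It is free and $*$-invariant. Let $\cM$ be the set of finite combinations, with non-negative coefficients in $\bbD$, of symbols $[u]$ with $u\in W$, subject to
\[
[0]=0,\qquad[-u]=[u^*]=[u].
\]
For any model with entry vectors in $W$, and any $\lambda\in2^\bbZ$, we call
\[
\frac1{\lambda^2k}\sum_{x\neq y}[\lambda u_{xy}]\in\cM
\]
its \emph{profile} at scale $\lambda$. A direct sum of families with the same profile at scale $\lambda$ again has that profile.

\begin{lemma}\label{LEMexchange}
Let $\kappa\in\cM$, $u,v\in W$ and $0<t\in\bbD$. If $\kappa+2t[u]+2t[v]$ is a profile, then so is $\kappa+t[u+v]+t[u-v]$.
\end{lemma}

\begin{proof}
We may assume that $u,v\neq0$. Take a model of degree $k$ with the given profile at scale $\lambda$. By passing to a direct sum of copies, we may assume that $s=t\lambda^2k$ is an integer. Call an ordered pair of distinct indices an arc. An arc and its reverse together contribute $2[\lambda u_{xy}]/(\lambda^2k)$ to the profile. Hence there are arcs $e_1,\dots,e_s$ with entry vectors $\pm u/\lambda$ and arcs $e'_1,\dots,e'_s$ with entry vectors $\pm v/\lambda$, whose $2s$ underlying pairs are distinct. Partition the arcs into \emph{bundles}, namely the sets $\{e_i,e'_i\}$, their reverses, and singletons.

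Fix an odd prime $P>k^2$. For a large odd prime $n$, let $T$ be the subgroup of index $P-1$ in $\bbF_{P^n}^\times$. Its order $(P^n-1)/(P-1)$ is odd, so $-1\notin T$. Assign distinct cosets of $T$ to the bundles so that reversing a bundle negates its coset. By Lemma~\ref{LEMcyc}, there are field elements $a_1,\dots,a_k$ such that $a_y-a_x$ lies in the coset of the bundle containing $(x,y)$.

Two different primes $n$ give coprime values of $|T|$. So for every large power $h$ of $2$ there is a list $F_1,\dots,F_c$ of such fields, repetitions allowed, with subgroups $T_i$ and elements $a^{(i)}_x$ as above, such that $k(|T_1|+\dots+|T_c|)=h$. Put
\[
X=F_1\oplus\dots\oplus F_c,\qquad\Pi=\{(i,z,x)\mid1\leq i\leq c,\ z\in T_i,\ 1\leq x\leq k\},
\]
so that $|\Pi|=h$. For each $\xi\in X$, each $i$ and each $z\in T_i$, place a copy of the model on the indices $(\xi+za^{(i)}_x,(i,z,x))$ with $1\leq x\leq k$. These index sets partition $X\times\Pi$.

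View the resulting direct sum as a matrix of $h\times h$ blocks indexed by $X$. The diagonal blocks are $\tau I$. For $\xi\neq\eta$, the $(\xi,\eta)$-block is zero unless $\eta-\xi$ lies in some $F_i$ and in the coset of a bundle. In that case, for each arc $(x,y)$ of the bundle, it has the entry $u_{xy}$ in row $(i,z,x)$ and column $(i,z,y)$, where $z$ is determined by $\eta-\xi=z(a^{(i)}_y-a^{(i)}_x)$. Its other entries are zero. Since the $a^{(i)}_x$ are distinct, the two entries given by a bundle of size two lie in different rows and different columns. For each $\xi$, each bundle occurs in exactly $h/k$ blocks.

Now take a Hadamard matrix $H$ of order $h$ and replace every block $Y$ by $h^{-1}H^\T YH$. This is conjugation by an orthogonal matrix, so we again have representations, and the diagonal blocks remain $\tau I$. A block with a single entry $w$ becomes a block with all entries $\pm w/h$. A block with two entries $w,w'$ becomes one with half of its entries $\pm(w+w')/h$ and half $\pm(w-w')/h$, because distinct rows of $H$ are orthogonal. Therefore the new profile at scale $\lambda h$ is
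\[
\frac1{\lambda^2k}\Bigg(\sum_{\{e\}}[\lambda u_e]+\frac12\sum_{\{e,e'\}}\big([\lambda(u_e+u_{e'})]+[\lambda(u_e-u_{e'})]\big)\Bigg),
\]
where the sums run over bundles. There are $2s$ bundles of size two, so this equals $\kappa+t[u+v]+t[u-v]$.

The new degree is $h$ times a power of $P$. Repeat the construction with a second prime in place of $P$ and the same $h$. A suitable direct sum of copies of the two families has degree a power of $2$, and is the required model.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{THEentries}
Suppose that the entry vectors of a model span $W$. Let $z_1,\dots,z_p$ also span $W$, and suppose that the second moment of the model is $\sum_im_i\,z_i\otimes z_i$ with $0<m_i\in\bbD$. Then there are $\lambda\in2^\bbZ$ and a model each of whose entry vectors is $0$, $\pm z_i/\lambda$ or $\pm z_i^*/\lambda$ for some $i$.
\end{theorem}

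\begin{proof}
Let $\mu$ be the profile of the given model at scale $1$, and let $\nu=\sum_im_i[z_i]$. It suffices to show that $\nu$ is a profile. Let $\sim$ be the smallest equivalence relation on $\cM$ such that
\begin{equation}\label{Eqmove}
\kappa+2t[u]+2t[v]\sim\kappa+t[u+v]+t[u-v]
\end{equation}
for all $\kappa$, $t$, $u$ and $v$ as in Lemma~\ref{LEMexchange}. It respects addition and multiplication by positive elements of $\bbD$.

First we show that the set of profiles is a union of classes of $\sim$. Lemma~\ref{LEMexchange} passes from the left side of~\eqref{Eqmove} to the right side. Conversely, suppose that the right side is a profile. Let $\delta$ be the linear bijection of $\cM$ with $\delta[w]=\frac14[2w]$. Apply the lemma to the pair $(u+v,u-v)$, and then to the pair $(w,w)$ for each term $[w]$ of $\kappa$. We find that $\delta(\kappa+2t[u]+2t[v])$ is a profile. Halving the scale of a profile applies $\delta^{-1}$ to it, so the left side of~\eqref{Eqmove} is a profile. It remains to prove that $\mu\sim\nu$.

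Take the free $\bbD$-module on the nonzero symbols and factor out all the elements $[u+v]+[u-v]-2[u]-2[v]$. The image $F(u)$ of $[u]$ satisfies the parallelogram law. By the identity of Jordan and von Neumann~\cite{JvN}, the map $\Phi(u,v)=\frac14(F(u+v)-F(u-v))$ is biadditive, hence $\bbD$-bilinear, and $F(u)=\Phi(u,u)$. The hypothesis on second moments therefore shows that $\mu$ and $\nu$ have the same image. So $\mu-\nu=\sum_j(\mu_j-\nu_j)$ for some $\mu_j\sim\nu_j$ in $\cM$. With $\kappa=\sum_j\nu_j$ we obtain
\begin{equation}\label{Eqcat}
\mu+\kappa\sim\nu+\kappa.
\end{equation}

To cancel $\kappa$, consider the set $W'$ of all $w\in W$ such that $\mu\sim t[w]+\mu'$ for some $t>0$ and $\mu'\in\cM$. If $v,w\in W'$, then averaging their two relations and applying~\eqref{Eqmove} gives $v\pm w\in W'$. Also $[w]\sim4[w/2]$. Thus $W'$ is a submodule containing all entry vectors, and so $W'=W$. Averaging once more, we have $\mu\sim\varepsilon\kappa+\mu'$ for some $\mu'\in\cM$ and some $\varepsilon=2^{-n}\leq1$. By~\eqref{Eqcat},
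\[
\mu+\varepsilon\mu\sim\mu'+\varepsilon(\kappa+\mu)\sim\mu'+\varepsilon(\kappa+\nu)\sim\mu+\varepsilon\nu.
\]
Using this $2^n$ times gives $2\mu\sim\mu+\nu$. Since the $z_i$ span $W$, the same argument gives $2\nu\sim\mu+\nu$. Hence $\mu\sim\nu$.
\end{proof}

\section{Balanced models}\label{sec4}

Fix $q=2^{2^i}$ large enough that every $q\pi_a$ is an integer. For $t\in\bbF_q$, let $\chi_t(\gamma)=(-1)^{\tr(t\gamma)}$, where $\tr$ on a finite field denotes the absolute trace. Call a function $\bbF_q\to\{\ell_1,\dots,\ell_d\}$ \emph{balanced} if it takes each value $\ell_a$ exactly $q\pi_a$ times.

The negative of a balanced function need not be balanced, so the signs in Theorem~\ref{THEentries} must be removed. The next lemma trades them for translations.

\begin{lemma}\label{LEMsign}
Let $\sigma_{xy}=\sigma_{yx}\in\{1,-1\}$ for distinct $x,y\in\{1,\dots,k\}$. For every sufficiently large $n$, there are rational orthogonal matrices $U_x^t$ of order $4^n$, where $t\in\bbF_q^\times$, and matrices $G_{xy}$ over $\bbF_q$ such that
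\[
U_x^t(U_y^t)^\T=\sigma_{xy}\,2^{-n}\chi_t(G_{xy})\quad\text{for all $x\neq y$ and $t\in\bbF_q^\times$},
\]
where $\chi_t$ is applied entrywise.
\end{lemma}

\begin{proof}
Kronecker products multiply the signs and add the exponents $n$. So it suffices to treat every $n$ with $2^n\geq\max\{k,q\}$ when at most one pair $\{x_0,y_0\}$ has sign $-1$.

Let $F=\bbF_{2^n}$ and $e(z)=(-1)^{\tr z}$. Choose distinct $p_1,\dots,p_k\in F$ and an additive surjection $\kappa\colon F\to\bbF_q$. Then $\chi_t(\kappa(z))=e(t'z)$ for some $t'\in F^\times$. Define quadratic forms on $F^2$ by
\[
Q_x(z)=\delta_{xx_0}z_1^2+p_xz_1z_2+c\,\delta_{xy_0}z_2^2,
\]
where $\tr(c/(p_{x_0}+p_{y_0})^2)=1$ if $\sigma_{x_0y_0}=-1$, and $c=0$ otherwise. For $x\neq y$, the form $Q=Q_x+Q_y$ has a non-degenerate polar form. It is anisotropic if $\sigma_{xy}=-1$ and hyperbolic otherwise. Hence $\sum_ze(t'Q(z))=\sigma_{xy}2^n$ for every $t'\neq0$.

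Let $U_x^t$ have $(w,z)$-entry $2^{-n}e(t'(w\cdot z+Q_x(z)))$ for $w,z\in F^2$. This matrix is orthogonal. Given $w$ and $w'$, choose $z^0$ with $(w+w')\cdot z=Q(z+z^0)+Q(z)+Q(z^0)$ for all $z$. The $(w,w')$-entry of $U_x^t(U_y^t)^\T$ is then
\[
4^{-n}\sum_ze\big(t'(Q(z+z^0)+Q(z^0))\big)=\sigma_{xy}2^{-n}\chi_t(\kappa(Q(z^0))).
\]
As $z^0$ does not depend on $t$, the lemma follows.
\end{proof}

In the main result of this section, it is essential for later use that $m$ is odd.

\begin{theorem}\label{THEbalanced}
There is an integer $m$, with $m-1$ a power of $q$, such that the following holds. For every sufficiently large $n$, there is a model $(M^{j,t})$ indexed by $\bbZ_m\times\bbF_q^\times$ for which the functions
\[
Z^j_{xy}(\gamma)=2^n\sum_{t\in\bbF_q^\times}M^{j,t}_{xy}\,\chi_t(\gamma)\qquad(x\neq y)
\]
have these properties:
\begin{enumerate}[\rm(a)]
\item each $Z^j_{xy}$ is zero or balanced;
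\item $\sum_{j\in\bbZ_m}Z^j_{xy}=0$;
\item for each $j$, the pairs $\{x,y\}$ with $Z^j_{xy}\neq0$ form a regular graph of valency $(q-1)4^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M$ be the representation from Lemma~\ref{LEMseed}, with indices $1,\dots,k_0$. Let $m=2^{2^l}+1$ with $l$ large. Then $m-1$ is a power of $q$, and Lemma~\ref{LEMpbd} applies to $m$. Every prime divisor of $m$ is congruent to $1$ modulo $2^{l+1}$, so it exceeds $k_0$. Let $W$ be the module of tuples $(u^{j,t})$ of elements of $L$ with $\sum_ju^{j,t}=0$ for every $t$. Put $g_{jj}=1$, and $g_{jj'}=-1/(m-1)$ for $j\neq j'$. Let $\Sigma$ be the tensor whose component at $((j,t),(j',t'))$ is $\delta_{tt'}g_{jj'}C$.

First we construct a model whose entry vectors span $W$ and whose second moment is $\Sigma$. Apply Lemma~\ref{LEMint} to the group ring over $\bbD$ of the cyclic group of order $m$, modulo the sum of the group elements. Here the involution is inversion, and the module is the space of vectors in $\bbQ^m$ with zero sum. The image of a generator is an orthogonal matrix $U$ of size $4(m-1)$ with $U^m=I$ and $\tr U^{j-j'}=4(m-1)g_{jj'}$. Moreover, the functions $j\mapsto(U^j)_{ab}$ span the module of functions $\bbZ_m\to\bbD$ with zero sum.

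Take a finite field $F\supseteq\bbF_q$ containing distinct elements $p_1,\dots,p_{k_0}$, and let $P(c)$ be the permutation matrix of translation by $c\in F$. Conjugate $M\otimes I\otimes I$ by the block diagonal matrix whose $x$-th block is $U^{jx}\otimes P(p_xt)$. This gives a representation, indexed by $(j,t)$, with $(x,y)$-block
\[
M_{xy}\,U^{j(x-y)}\otimes P((p_x+p_y)t).
\]
These representations form a model. For $x\neq y$, the matrices $P((p_x+p_y)t)$ for different $t$ have disjoint supports, and $x-y$ is a unit modulo $m$. Hence the entry vectors span $W$, and by~\eqref{Eqrow} the second moment is $\Sigma$.

Next we choose the target vectors. Fix a balanced function $f$ and put $\hat f(t)=q^{-1}\sum_\gamma f(\gamma)\chi_t(\gamma)$. By~\eqref{Eqmoments} and Parseval's identity, $\hat f(0)=0$ and $\sum_t\hat f(t)\otimes\hat f(t)=C$. By Fourier inversion, the $\hat f(t)$ span $L$. Take a family of subsets of $\bbZ_m$ as in Lemma~\ref{LEMpbd}. Identify each subset $S$ in the family with a field of order $|S|$, and choose an additive surjection $\kappa_S\colon S\to\bbF_q$. For $a\in S^\times$, $c\in\bbF_q^\times$ and $s\in\bbF_q$, define
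\[
Z^j(\gamma)=\begin{cases}f(c\gamma+\kappa_S(aj)+s)&\text{if }j\in S,\\0&\text{otherwise.}\end{cases}
\]
Each $Z^j$ is zero or balanced, and $\sum_jZ^j=0$. We have $Z^j=\sum_{t\neq0}z^{j,t}\chi_t$, where
\[
z^{j,t}=\hat f(t/c)\,\chi_{t/c}(\kappa_S(aj)+s)\ \text{ for }j\in S,\qquad z^{j,t}=0\ \text{ for }j\notin S.
\]
This defines one vector $z\in W$ for each $(S,a,c,s)$.

These vectors span $W$. Indeed, taking the average over $s$ against $\chi_{t/c}(s)$ isolates the component $t$. As $a$ varies, $j\mapsto\chi_{t/c}(\kappa_S(aj))$ runs through the nontrivial characters of $S$, which span the zero-sum functions $S\to\bbD$. As $c$ varies, the $\hat f(t/c)$ span $L$. Finally, any two elements of $\bbZ_m$ lie in some $S$.

For $j,j'\in S$, summing successively over $s$, $a$ and $c$ gives
\[
\sum_{a,c,s}z^{j,t}\otimes z^{j',t'}=q\,\delta_{tt'}(|S|\delta_{jj'}-1)\,C.
\]
Since $\sum_{S\ni j}(|S|-1)=m-1$, the sum of all the tensors $z\otimes z$ is $q(m-1)\Sigma$. As $q(m-1)$ is a power of $2$, Theorem~\ref{THEentries} applies.

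We obtain a model with entry vectors $\sigma_{xy}z_{xy}/\lambda$, where $\sigma_{xy}=\sigma_{yx}=\pm1$ and each $z_{xy}$ is $0$, a target vector $z$, or some $z^*$. In each case the functions $\sum_tz_{xy}^{j,t}\chi_t$ satisfy~(a) and~(b). Apply Lemma~\ref{LEMsign} to the signs $\sigma_{xy}$, with the exponent $n'$ given by $2^n=\lambda2^{n'}$. Conjugate the representation with index $(j,t)$, tensored with $I$, by the block diagonal matrix with blocks $U_x^t$. The diagonal blocks remain $\tau I$, and the $(x,y)$-block becomes $2^{-n}z_{xy}^{j,t}\chi_t(G_{xy})$. So at each position the functions $Z^j$ are either all zero or common translates of the functions $\sum_tz_{xy}^{j,t}\chi_t$. This proves~(a) and~(b).

If $Z^j_{xy}$ is balanced, then $\sum_tM^{j,t}_{xy}\otimes M^{j,t}_{xy}=4^{-n}C$ by Parseval's identity. Summing~\eqref{Eqrow} over $t\in\bbF_q^\times$ now gives~(c).
\end{proof}

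\section{The primitive schemes}\label{sec5}

Keep $q$ and $m$ from Section~\ref{sec4}, and write $\mathbf1$ for an all-ones vector. We first construct a representation that has the form we need, except that zero entries are still allowed.

\begin{lemma}\label{LEMsparse}
There are arbitrarily large powers $h$ of $2$ with the following property. For every sufficiently large power $v$ of $2$, the algebra $\cA$ has a representation $R$ of degree $hv$ such that:
\begin{enumerate}[\rm(a)]
\item $R(\alpha)\mathbf1=\psi(\alpha)\mathbf1$ for all $\alpha$;
\item every diagonal entry is $\tau+\ell_1/h$;
\item every off-diagonal entry is $0$ or $\ell_a/h$ for some $a$;
\item every row has exactly $h^2-1$ nonzero off-diagonal entries.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be a large power of $m-1$ with odd exponent, so that $m$ divides $r+1$ and $\bbF_q\subseteq\bbF_r$. Let $E_1$, $E_2$ and $E_3$ be copies of $\bbF_r^2$. Let $V$ be an elementary abelian group of order $h=r^6$, and identify its character group, written additively, with $E_1\oplus E_2\oplus E_3$. We partition the nontrivial characters into \emph{tiles} of two kinds:
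\begin{itemize}
\item \emph{full} tiles $(\Lambda\setminus\{0\})+E_{i+1}$, where $\Lambda$ is a $1$-dimensional $\bbF_q$-subspace of $E_i$ and subscripts are read modulo $3$;
\item \emph{punctured} tiles $(\Lambda\setminus\{0\})+(E_2\setminus\{0\})$, where $\Lambda$ is a $1$-dimensional $\bbF_q$-subspace of $E_1\oplus E_3$ lying in neither summand.
\end{itemize}
The full tiles cover the characters with one or two nonzero components, and the punctured tiles cover those with three.

For a given tile, write $E$ for the group $E_{i+1}$ or $E_2$ in its definition, and $E^\perp\leq V$ for the annihilator of $E$. Choose a homomorphism $\varphi\colon V\to\bbF_q$ with $\Lambda=\{\chi_t\circ\varphi\mid t\in\bbF_q\}$. Since $\Lambda\cap E=0$, the values of $\varphi$ are equidistributed on each coset of $E^\perp$. Attach to the tile a model from Theorem~\ref{THEbalanced}, with $2^n=r^2$ if the tile is full and $2^n=r$ if it is punctured. Label the $r+1$ one-dimensional $\bbF_r$-subspaces $S$ of $E_2$ by elements $j(S)\in\bbZ_m$, using each label equally often.

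Let $Y$ be the Cartesian product of the index sets of the attached models, one for each tile, and of one further set chosen so that $|Y|=v$. A \emph{line} of a tile is a subset of $Y$ obtained by fixing all coordinates except the one belonging to that tile. The lines of each tile partition $Y$, and two distinct points lie on at most one line altogether.

For each character $\xi$ of $V$ we define a representation $R^\xi$ with index set $Y$. For the trivial character put $R^0=\psi I$. Otherwise write $\xi=\chi_t\circ\varphi+\eta$ in its tile, with $\eta\in E$. Let $R^\xi$ be the direct sum, over the lines of the tile, of copies of $M^{j,t}$. Here $j=0$ if the tile is full, and $j=j(\bbF_r\eta)$ if it is punctured. Now let $R$ be the representation on $Y\times V$ with entries
\[
R_{(y,w),(y',w')}=\frac1h\sum_\xi R^\xi_{yy'}\,\xi(z),\qquad z=w+w'.
\]
It is orthogonally equivalent to the direct sum of the $R^\xi$, and it satisfies~(a).

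For $y=y'$, the entry is $\tau\delta_{ww'}+(\psi-\tau)/h=\tau\delta_{ww'}+\ell_1/h$, which gives~(b). If $y\neq y'$ lie on no common line, then the entry is $0$. Suppose that they lie on a line, and let $Z^j$ be the functions of Theorem~\ref{THEbalanced} for this pair of indices. For a full tile, the entry is
\[
\frac1{hr^2}\,Z^0(\varphi(z))\sum_{\eta\in E}\eta(z)=\begin{cases}Z^0(\varphi(z))/h&\text{if }z\in E^\perp,\\0&\text{otherwise.}\end{cases}
\]
For a punctured tile, Theorem~\ref{THEbalanced}(b) gives $\sum_SZ^{j(S)}=0$, so the entry is
\[
\frac1{hr}\sum_SZ^{j(S)}(\varphi(z))\Big(-1+\sum_{\eta\in S}\eta(z)\Big)=\frac1h\sum_{S\colon z\in S^\perp}Z^{j(S)}(\varphi(z)).
\]
If $z\in E^\perp$, then the last sum runs over all $S$ and vanishes. Otherwise it has exactly one term, and the subspace $S$ depends only on the coset $z+E^\perp$. This proves~(c). It also shows that, among the nonzero entries of a row with $y'\neq y$, the value $\ell_a/h$ occurs in proportion $\pi_a$.

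Let $D$ be the number of these entries in a row. Evaluate the diagonal entry of $R(\alpha\beta^*)=R(\alpha)R(\beta)^\T$ in this row. The left side is $(1-\frac1h)\tau(\alpha\beta^*)+\frac1h\psi(\alpha)\psi(\beta)$. On the right side, the positions with $y'=y$ contribute $(1-\frac1h)\tau(\alpha)\tau(\beta)+\frac1h\psi(\alpha)\psi(\beta)$, and the others contribute $DC(\alpha,\beta)/h^2$ by~\eqref{Eqmoments}. Hence $D=h(h-1)$. Adding the $h-1$ off-diagonal positions with $y'=y$ gives~(d).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{THEexist}$]
Fix a large $h$ as in Lemma~\ref{LEMsparse}. Take a model from Theorem~\ref{THEbalanced} with $2^n=h$, and retain only the representations $M^t=M^{0,t}$ and the functions $Z_{xy}=Z^0_{xy}$. Let $H$ be the graph of pairs with $Z_{xy}\neq0$. Its order is a power of $2$, and it is regular of valency $(q-1)h^2$.

Let $Q$ be a sufficiently large power of $q$, and put $N=hQ$ and $\rho=(Q-1)/(q-1)$. Take $R$ from Lemma~\ref{LEMsparse} with $v=N$, so that its index set $X$ has size $h^2Q$. The pairs of distinct indices at which $R$ has entry zero form a regular graph of valency
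\[
h^2Q-h^2=\rho(q-1)h^2.
\]
By Lemma~\ref{LEMdec}, its edges can be partitioned into copies of $H$. Each $x\in X$ lies in exactly $\rho$ copies. We label the vertices of each copy by the corresponding vertices of $H$.

For each $x$, choose pairwise non-proportional nonzero $\bbF_q$-linear maps $\varphi_{x,c}\colon\bbF_Q\to\bbF_q$, one for each copy $c$ through $x$. The functions $\chi_t\circ\varphi_{x,c}$ with $t\neq0$ are then exactly the nontrivial characters of $\bbF_Q$. Thus the vectors
\[
e_x\otimes\mathbf1\quad\text{and}\quad e_x\otimes(\chi_t\circ\varphi_{x,c})
\]
form an orthogonal basis of $\bbQ^{X}\otimes\bbQ^{\bbF_Q}$, all of squared length $Q$. Define $B$ to act as $R$ on the vectors $e_x\otimes\mathbf1$. For each $c$ and $t$, let it act as $M^t$ on the vectors $e_x\otimes(\chi_t\circ\varphi_{x,c})$ with $x\in c$. Then $B$ is a representation of degree $N^2$, and $B(\alpha)\mathbf1=\psi(\alpha)\mathbf1$.

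In the standard basis, the entry of $B$ at $((x,w),(x',w'))$ is as follows.
\begin{itemize}
\item If $x=x'$, it is $R_{xx}/Q+\tau(\delta_{ww'}-1/Q)=\tau\delta_{ww'}+\ell_1/N$.
\item If $x\neq x'$ and $R_{xx'}\neq0$, it is $R_{xx'}/Q$.
\item Otherwise $\{x,x'\}$ is an edge of exactly one copy $c$, and the entry is $Z_{ii'}(\varphi_{x,c}(w)+\varphi_{x',c}(w'))/N$, where $i$ and $i'$ are the labels of $x$ and $x'$ in $c$.
\end{itemize}
Copies that contain $x$ and $x'$ as non-adjacent vertices contribute nothing, since all the $M^t$ vanish at non-edges of $H$. Hence every off-diagonal entry of $B$ is $\ell_a/N$ for exactly one $a$. So there are $\{0,1\}$-matrices $A_1,\dots,A_d$ with sum $J-I$ such that
\[
N\,B(\alpha)=\big(N\tau(\alpha)+\ell_1(\alpha)\big)I+\sum_a\ell_a(\alpha)A_a.
\]
Substituting $\ell_a(b_c)=\delta_{ac}-\pi_c$ gives~\eqref{Eqclasses}.

By~\eqref{Eqclasses}, transposition permutes the $A_a$ as $*$ permutes the $b_a$, and $A_a$ has constant row sum $(N-1)(\pi_aN+\delta_{a1})>0$. Moreover, $I,A_1,\dots,A_d$ span $B(\cA)+\bbQ J$. This space is an algebra, since $B(\alpha)J=JB(\alpha)=\psi(\alpha)J$. So we have an association scheme. The map
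\[
(c,\alpha)\mapsto cJ/N^2+B(\alpha)(I-J/N^2)
\]
is a homomorphism from $\bbQ\times\cA$ onto its adjacency algebra. Both algebras have dimension $d+1$, so it is an isomorphism.

Finally, each eigenvalue of $A_a$ on $\mathbf1^\perp$ is $N(\zeta-\pi_a)-\delta_{a1}$ for some root $\zeta$ of the minimal polynomial of $b_a$. These eigenvalues are $O(N)$, whereas the valency is at least $\pi_aN(N-1)$. For large $N$ the valency is therefore a simple eigenvalue, and every class is connected. Thus the scheme is primitive.
\end{proof}

\section{Admissible bases}\label{sec6}

It remains to supply admissible bases.

\begin{lemma}\label{LEMcubic}
The basis in Construction~$\ref{CONcubic}$ is admissible.
\end{lemma}

\begin{proof}
The polynomial $x^3-6x-3$ is irreducible by Eisenstein's criterion and has discriminant $621>0$, so $K$ is a totally real cubic field. We have $b_2+b_3+b_4=1$ in $K$. The traces of $1,\theta,\theta^2,\theta^3,\theta^4$ are $3,0,12,9,72$, which gives
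\[
\Tr(b_2)=\Tr(b_2^2)=\tfrac3{32},\qquad\Tr(b_3)=\Tr(b_3^2)=\tfrac34,\qquad\Tr(b_2b_3)=0.
\]
It follows that $\Tr(b_2b_4)=\Tr(b_3b_4)=0$. The matrix expressing $1,b_2,b_3$ in terms of $1,\theta,\theta^2$ has entries in $\bbD$ and determinant $\pm2^{-6}$. Hence the $\bbD$-span of $b_1,\dots,b_4$ is the ring $\bbD\times\bbD[\theta]$.
\end{proof}

\begin{lemma}\label{LEMpad}
Let $\cB$ be an algebra with a positive involution. For some $s$, the algebra $\cB\times\bbQ^s$ has an admissible basis.
\end{lemma}

\begin{proof}
Orthogonality refers to the form $\Tr(\alpha^*\beta)$. Let $k_1,\dots,k_f$ be an orthogonal basis of the skew elements of $\cB$, and put $\cB'=\cB\times(\bbQ^8)^f$. By the four square theorem, the $i$-th factor $\bbQ^8$ contains an element $c_i=(z,-z)$, with $z\in\bbQ^4$, of the same norm as $k_i$. Extend $1,c_1,\dots,c_f$ to an orthogonal basis $1,c_1,\dots,c_g$ of the symmetric elements of $\cB'$. After multiplying all the $k_i$ and $c_i$ by a suitable common integer, we may assume that together with $1$ they span a ring over $\bbZ$, and that each $d_i=\Tr(c_i^2)$ is an integer divisible by $3$. Let $O'$ be the $\bbD$-span of this ring.

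For each $i\leq g$, choose an integer $n_i\geq4d_i/3$ such that $n_i-d_i$ is a power of $2$. Choose $s'>\sum_in_i$ such that $\cA=\cB'\times\bbQ^{s'}$ has dimension a power of $2$, and let $\tau=\Tr/\dim\cA$. Allot to each $i$ its own set of $n_i$ primitive idempotents $e_1,\dots,e_{n_i}$ of $\bbQ^{s'}$. Put
\[
x=\sum_te_t,\qquad y=c_i+\sum_ty_te_t,
\]
where $4d_i/3$ of the coefficients $y_t$ equal $1/2$ and the others equal $-1$. Then
\[
\Tr(x^2)=\Tr(y^2)=n_i,\qquad\Tr((x-y)^2)=4(n_i-d_i).
\]
The last number is a unit of $\bbD$. So the reflection $\sigma$ in $x-y$ preserves the $\bbD$-span of $c_i,e_1,\dots,e_{n_i}$ and sends $y$ to $x$. Therefore $\sigma(c_i)$ and the $y_t\sigma(e_t)$ form an orthogonal $\bbD$-basis of this span, consisting of symmetric elements with sum $x$. If $i\leq f$, replace $\sigma(c_i)$ by the two elements $(\sigma(c_i)\pm k_i)/2$. These are orthogonal, are interchanged by $*$, and have sum $\sigma(c_i)$.

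Take all these elements, together with the identity of $\cB'$ and the idempotents that were not allotted, and call one of those idempotents $b_1$. We obtain an orthogonal $\bbD$-basis of the ring $O'\times\bbD^{s'}$ that is permuted by $*$ and has sum $1$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{THEmain}$]
By Lemma~\ref{LEMcubic} and Theorem~\ref{THEexist}, there are infinitely many primitive symmetric schemes with four classes and adjacency algebra $\bbQ^2\times K$. Their splitting field is the Galois closure of $K$. Its Galois group is $\Sym(3)$, since $621$ is not a square. This group is non-abelian, which proves~(a).

Transposition is a positive involution of every adjacency algebra, and it preserves each direct factor. Conversely, if $\cB$ has a positive involution, then Lemma~\ref{LEMpad} and Theorem~\ref{THEexist} give a primitive scheme with adjacency algebra $\cB\times\bbQ^{s+1}$. This proves~(b).

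The adjacency algebra of a commutative scheme is thus a product of totally real and CM fields, all totally real if the scheme is symmetric. The splitting field is the compositum of their Galois closures, so it is of the type stated in~(c). Conversely, let $\cB$ be a totally real or CM Galois field, with complex conjugation as its involution. The primitive scheme with adjacency algebra $\cB\times\bbQ^{s+1}$ is commutative with splitting field $\cB$, and it is symmetric if $\cB$ is totally real.
\end{proof}

\section{Concluding remarks}\label{sec7}

The eigenvalues of the schemes in Theorem~\ref{THEmain}(a) can be read off from~\eqref{Eqclasses}. The first class is a strongly regular graph of Latin square type with valency $(N-1)(N/4+1)$. For $a\in\{2,3,4\}$, the class $A_a$ has valency $\pi_aN(N-1)$, and its other eigenvalues are $-N\pi_a$ and the three conjugates of $N(b_a-\pi_a)$. Each conjugate has multiplicity $N(N-1)/4$.

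Our proof uses asymptotic existence theorems and gives no useful bound on $N$. By contrast, the feasible parameter sets left open in~\cite{HM} include some on $45$, $76$ and $93$ vertices.

\begin{question}
What is the smallest order of a primitive commutative association scheme with non-cyclotomic eigenvalues?
\end{question}

The classes of such a scheme cannot be the orbital digraphs of a group. A weaker form of symmetry, closer to that studied in~\cite{Babai,LXZZ}, is not excluded.

\begin{question}
Can the automorphism group of a commutative association scheme with non-cyclotomic eigenvalues be primitive on the vertices?
\end{question}

Finally, all our schemes have order a power of $2$. Hanaki and Uno~\cite{HU} proved that every scheme of prime order is commutative, and determined its eigenvalues under the assumption that they are cyclotomic. Our method does not reach this case.

\begin{question}
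Does every association scheme of prime order have cyclotomic eigenvalues?
\end{question}

\end{document}
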